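# An integral test for explosion of the stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for finite-time explosion of $\partial_tu=\Delta u+\sigma(u)\dot W$ when $\sigma(z)/z$ is nondecreasing. For space-time white noise in dimension one, explosion has positive probability if and only if $\int^\infty z^2\sigma(z)^{-2}dz<\infty$. For noise with Riesz covariance $|x-y|^{-\beta}$ in dimension $d$, the condition is $\int^\infty(z/\sigma(z))^{2d/(2-\beta)}dz<\infty$. This proves the conjecture of Salins and Zhang that the critical exponent is $1+(2-\beta)/(2d)$, for the Laplacian with Dirichlet or periodic boundary conditions. On the torus we also determine the tail of $\sup_{t,x}u$ up to constants.

## 1. Introduction

Let $D$ be either the torus $\mathbb T=\mathbb R^d/\mathbb Z^d$ or a bounded connected Lipschitz domain in $\mathbb R^d$ with zero Dirichlet boundary conditions. Consider
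$$\partial_tu=\Delta u+\sigma(u)\dot W,\qquad u(0,\cdot)=u_0 .$$
The function $u_0\ge0$ is continuous on $\overline D$, vanishes on $\partial D$, and is not identically zero. The Gaussian noise has covariance $\delta(t-s)R(x,y)$ of one of two types.

* **(W)** $d=1$ and $R(x,y)=\delta(x-y)$. In this case put $\beta=1$.
* **(R)** $0<\beta<\min(2,d)$, and $R$ is a covariance kernel with $c|x-y|^{-\beta}\le R(x,y)\le C|x-y|^{-\beta}$ on $D\times D$.

We assume that $\sigma$ is locally Lipschitz on $[0,\infty)$ and that
$$\sigma(z)=z\,g(z),\qquad g:(0,\infty)\to(0,\infty)\ \text{nondecreasing}.$$
Let $\tau_H$ be the first time that $\sup_xu(t,x)\ge H$. There is a unique nonnegative mild solution up to the explosion time $\tau_\infty=\sup_H\tau_H$. Put
$$M_t=\int_Du(t,x)\,dx,\qquad \theta=\frac{2-\beta}{2d},\qquad S(H)=1+\int_1^H\Big(\frac z{\sigma(z)}\Big)^{1/\theta}dz\quad(1\le H\le\infty).$$

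### Previous results

For white noise and $\sigma(z)=z^\gamma$, Mueller [10] proved non-explosion for $\gamma<3/2$; see also Krylov [9]. Mueller and Sowers [12] proved explosion with positive probability for large $\gamma$. Mueller [11] proved it whenever $\sigma(z)\ge cz^\gamma$ with $\gamma>3/2$. Salins [13] proved non-explosion when $|\sigma(z)|\le C(1+|z|^{3/2})$. These results leave open coefficients such as $z^{3/2}\log^a(e+z)$, for every $a>0$.

For Riesz noise, Franzova [4] proved non-explosion for $\gamma<1+\theta$ under Dirichlet conditions. Salins and Zhang [14] reached $\gamma=1+\theta$. They conjectured that this exponent is critical and left explosion above it open [14, Section 1]. The more recent explosion results [5, 15] concern equations with a superlinear drift.

### New results

**Theorem 1.**

(a) If $S(\infty)=\infty$, then $\tau_\infty=\infty$ almost surely.

(b) If $S(\infty)<\infty$, then $P(\tau_\infty\le T)>0$ for every $T>0$.

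Thus $\sigma(z)=z^\gamma$ gives explosion exactly when $\gamma>1+\theta$, as conjectured in [14]. The coefficient $z^{1+\theta}\log^a(e+z)$, $a\ge0$, gives explosion exactly when $a>\theta$. For white noise this threshold is $a=1/2$, so both halves of the test go beyond [11, 13].

**Theorem 2.** There is a constant $C$, depending only on $D$, the noise and $\sigma(1)$, such that whenever $H<\infty$ and $S(H)\ge C(1+\|u_0\|_\infty)$,
$$P(\tau_H<\infty)\le \frac{CM_0}{S(H)}.$$
If $D=\mathbb T$, then also $P(\tau_H<\infty)\ge M_0/(C\,S(H))$.

For example, at the critical exponent on the torus, $P(\sup_{t,x}u\ge H)$ is of order $1/\log H$.

The non-explosion theorems of [13, 14] do not require monotonicity of $g$, and [14] also covers Neumann conditions and variable coefficients. We do not treat those extensions.

### Method

We start from the link between explosion and the martingale property used by Chen, Huang, Song and Zhu [1]. They give a probabilistic proof of the criterion of Delbaen–Shirakawa [3] and Kotani [7]: a nonnegative solution of $dX=a(X)dB$ is a true martingale if and only if $\int^\infty x\,a(x)^{-2}dx=\infty$. They also use a convex function with $\psi''(x)\asymp x/a(x)^2$, which goes back to [3].

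We apply such a function to the mass near every dyadic cube. Summing over all cubes shows that, if $S(\infty)<\infty$, the total mass has finite expected quadratic variation up to $\tau_\infty$. Kotani's criterion forbids this unless the solution explodes.

For the converse we split the solution into layers and change measure at small entropy cost. The weights of the layers follow the survival recursion for a critical branching process. The branching picture and the idea of splitting the solution come from [11, 12]. The idea of charging growth of the supremum to the quadratic variation of the mass comes from [13].

## 2. Preliminaries

In the Dirichlet case we rescale so that $D$ has diameter less than $1/4$. This changes $S$ by at most a constant factor. We regard $D$ as a subset of $\mathbb T$ and extend functions on $D$ by zero.

Distances are taken in the sup norm. Constants $c,C$ depend only on $D$, the noise and $\sigma(1)$, unless a subscript indicates otherwise. Notation introduced in Sections 3–5 is local to each section.

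Write $\langle f,f'\rangle=\int ff'$, $(f,f')_R=\iint f(x)f'(y)R(x,y)\,dx\,dy$ and $\|f\|_R^2=(f,f)_R$. Nonnegative functions have nonnegative inner products, so $\|\cdot\|_R$ is monotone on them. For functions supported in $D$,
$$\|f\|_R\le C\|f\|_{L^q},\qquad q=\frac{2d}{2d-\beta},\tag{1}$$
$$r^{-\beta}\iint_{|x-y|\le r}f(x)f(y)\,dx\,dy\le C\|f\|_R^2\qquad(f\ge0,\ r>0).\tag{2}$$
In case (R), (1) is the Hardy–Littlewood–Sobolev inequality and (2) is immediate. In case (W), (1) is trivial and (2) follows from Cauchy–Schwarz.

If $\varphi\ge0$, $\int\varphi\le V$ and $X=\langle u,\varphi\rangle>0$, then
$$\langle\sigma(u),\varphi\rangle\ge \tfrac12X\,g\big(X/(2V)\big),\tag{3}$$
because the set $\{u<X/(2V)\}$ contributes at most $X/2$ to $X$.

We use the following standard facts about equations with Lipschitz coefficients [2, 8]. Continuous mild solutions exist and are locally unique. Two solutions with the same initial value, noise and noise coefficient are ordered if their drifts are ordered.

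**Lemma 3.** Let $v\ge0$ be a continuous mild solution of $\partial_tv=\Delta v+b+f\dot W$, where $b,f$ are predictable and have second moments bounded on finite time intervals. There is a random measure $\eta\ge0$, without atoms in time, such that for smooth $\psi$ on $[0,\infty)\times\mathbb T$,
$$d\langle v,\psi\rangle=\big(\langle v,(\partial_t+\Delta)\psi\rangle+\langle b,\psi\rangle\big)dt+\int\psi f\,W(dt,dx)-\int\psi\,\eta(dt,dx).\tag{4}$$
If $D=\mathbb T$, then $\eta=0$.

*Proof.* On the torus this is the usual weak formulation. In the Dirichlet case, use (4) to define a continuous process $\eta_t(\psi)$, linear in $\psi$, for time-independent $\psi$.

Suppose $\psi\ge0$. The Dirichlet semigroup is dominated by the periodic one, so $P^D_\varepsilon\psi\le\psi+\varepsilon\Delta\psi+O(\varepsilon^2)$. Use this in the mild equation on consecutive time intervals of length $\varepsilon$, sum, and let $\varepsilon\to0$. Since $P^D_\varepsilon\psi\to\psi$ in $L^2(D)$, the terms containing $b$ and $f$ converge. It follows that $\eta_t(\psi)$ is nondecreasing.

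The Riesz representation theorem, applied through a countable dense space of test functions, gives the measure $\eta$. Time-dependent $\psi$ follow by approximation. ∎

## 3. The quadratic variation of the mass

**Proposition 4.** For $\varepsilon>0$ and $\max(1,\|u_0\|_\infty)<H\le\infty$,
$$E\int_0^{\tau_H}\|\sigma(u_t)\|_R^2\,dt\le C_\varepsilon S(H)M_0+\varepsilon M_0^2 .$$

By monotone convergence we may assume $H<\infty$. Throughout this section $t\le\tau_H$, so $u\le H$.

### Step 1. Local masses

Let $I\subset\mathbb T$ be a dyadic cube of generation $n$, with side $r_I=r_n=2^{-n}$ and centre $x_I$. For $n\ge1$ let $\hat I$ be its parent.

Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-3/2,3/2]$, is positive exactly on $(-2,2)$, and is convex near $\pm2$. Then $\chi''\ge-C\chi$. Put $\varphi_I(x)=\prod_i\chi((x-x_I)_i/r_I)$ for $n\ge3$, and $\varphi_I\equiv1$ for $n\le2$. For a constant $C_*$,
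$$1_{\{|x-x_I|\le3r_I/2\}}\le\varphi_I\le1_{\{|x-x_I|\le2r_I\}},\qquad \varphi_I\le\varphi_{\hat I}\le1_{\{|x-x_I|\le5r_I\}},\qquad \Delta\varphi_I\ge-C_*r_I^{-2}\varphi_I.$$

Set $X_I=\langle u,\varphi_I\rangle$. If $G$ is a smooth function of finitely many $X_I$, Lemma 3 and Itô's formula give
$$dG=\mathcal LG\,dt-\int G'(x)\,\eta(dt,dx)+d(\text{martingale}),\tag{5}$$
where $G'=\sum_I(\partial_IG)\varphi_I$ and
$$\mathcal LG=\sum_I\partial_IG\,\langle u,\Delta\varphi_I\rangle+\frac12\sum_{I,J}\partial_I\partial_JG\,\big(\sigma(u)\varphi_I,\sigma(u)\varphi_J\big)_R .$$

### Step 2. Critical masses

Let $A\ge2\cdot8^d$ be a constant to be fixed in Step 3. With $\sup\emptyset=0$, define
$$b_n=\sup\{h\in(0,H]:g(h)^2<Ar_n^{\beta-2}\},\qquad m_n=A\sum_{j\ge0}2^{-|n-j|}b_jr_j^d .$$
Write $m_I=m_n$ for $I$ of generation $n$. Since $g$ is nondecreasing,
$$\sum_nb_nr_n^d=\int_0^H\sum_nr_n^d\,1_{\{r_n^{2-\beta}<A/g(h)^2\}}\,dh\le2\int_0^H\min\big(1,A^{1/(2\theta)}g(h)^{-1/\theta}\big)\,dh .$$
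Also $b_n=H$ for all large $n$. Therefore
$$\sum_nm_n\le C_AS(H),\qquad \tfrac12\le \frac{m_{n+1}}{m_n}\le2,\qquad m_n>Ab_nr_n^d.\tag{6}$$

Put $\delta=(2-\beta)/(d+1)$. We claim that if $z=X_{\hat I}/m_I\ge1$, then
$$\|\sigma(u)\varphi_{\hat I}\|_R^2\ge cA\,r_I^{-2}m_I^2z^{2+\delta},\tag{7}$$
with $c$ independent of $A$.

Let $I$ have generation $n$. Put $h=X_{\hat I}/(Ar_n^d)\le H$ and $j=\lfloor(\log_2z)/(d+1)\rfloor$. By (6),
$$b_{n+j}<2^{(d+1)j}m_n/(Ar_n^d)\le h.$$
Hence $g(h)^2\ge Ar_{n+j}^{\beta-2}\ge\frac14Ar_n^{\beta-2}z^\delta$. By (2), and by (3) with $V=Ar_n^d/2$, the left side of (7) is at least $cr_n^{-\beta}X_{\hat I}^2g(h)^2$. This proves (7).

### Step 3. A functional for each cube

Let $a$ be smooth and nondecreasing, with $a=0$ on $(-\infty,1]$ and $a=1$ on $[2,\infty)$. Define $F$ by $F(0)=F'(0)=0$ and $F''(z)=a(z)z^{-1-\delta}$. This is a version of the function $\psi$ of [1] for the diffusion coefficient $z^{1+\delta/2}$. Kotani's integral converges for this coefficient, and indeed $0\le F'\le a/\delta$.

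On $0\le w\le z$ put
$$\Phi(w,z)=a(z/2)\big(\sqrt{1+w^2}-1\big)+C_1F(z).$$
The derivatives of $a(z/2)$ vanish unless $2\le z\le4$. So, for a large fixed $C_1$,
$$0\le\Phi\le Cza(z),\qquad 0\le\Phi_w,\Phi_z\le Ca(z),\qquad\Phi_{ww},\Phi_{wz}\ge0,\qquad\Phi_{zz}\ge a(z)z^{-1-\delta}.$$
Moreover $\Phi_{ww}\ge c$ when $w\le8$ and $z\ge4$.

Let $Z_I=m_I\Phi(w,z)$ with $w=X_I/m_I$ and $z=X_{\hat I}/m_I$. Then $0\le Z_I\le Ca(z)X_{\hat I}$ and $0\le Z_I'\le C\varphi_{\hat I}$.

The first-order terms of $\mathcal LZ_I$ are at least $-Cr_I^{-2}a(z)X_{\hat I}$. All second-order terms are nonnegative. By (7), the $\Phi_{zz}$ term is at least $cAr_I^{-2}a(z)X_{\hat I}$. These constants do not depend on $A$, so we can fix $A$ so large that
$$\mathcal LZ_I\ge C_*r_I^{-2}Z_I+\frac c{m_I}\|\sigma(u)\varphi_I\|_R^2\,1_{\{X_I\le8m_I,\ X_{\hat I}\ge4m_I\}}.\tag{8}$$

Call a cube *light* if $X_I\le8m_I$. Since $b_n=H$ for large $n$, (6) gives a deterministic generation $n_*\ge1$ in which every cube is light. If $M_t>8m_0$, then $\mathbb T$ is not light. In that case the maximal light cubes form a partition $\mathcal S$ of $\mathbb T$, with generations between $1$ and $n_*$. Each $I\in\mathcal S$ satisfies
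$$X_I\le8m_I,\qquad X_{\hat I}>8m_{\hat I}\ge4m_I.\tag{9}$$

### Step 4. Correlations between cubes

Fix $L\ge1$. In case (W) put $K_I=0$. In case (R) put
$$K_I=\sum_Q(r_I/r_Q)^{\beta/2}\varphi_Q,$$
where the sum is over dyadic cubes $Q$ with $r_Q\ge Lr_I$ and $8r_Q\le|x_Q-x_I|\le20r_Q$. In both cases $\Delta K_I\ge-C_*r_I^{-2}K_I$, and
$$\sum_IK_I(x)\varphi_{\hat I}(y)\le CL^{-\beta/2}\qquad\text{for all }x,y.\tag{10}$$
Indeed, a nonzero term $\varphi_Q(x)\varphi_{\hat I}(y)$ forces $r_Q\le|x-y|\le27r_Q$. So only boundedly many $Q$ contribute. For each of them, boundedly many $I$ contribute in each generation, and the sum over $r_I\le r_Q/L$ is geometric.

In case (R) we also have
$$K_I(x)\ge\big(r_I/|x-x_I|\big)^{\beta/2}\qquad\text{if }|x-x_I|\ge18Lr_I.\tag{11}$$
To see this, use the cube $Q\ni x$ with $9r_Q\le|x-x_I|<18r_Q$.

**Lemma 5.** There is a constant $B_L\ge1$ such that, with $Y_I=B_Lm_I+\langle u,K_I\rangle$, every bounded $f\ge0$ supported in $D$ satisfies
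$$\|f\|_R^2\le C\sum_{I\in\mathcal S}\frac{Y_I}{m_I}\|f\varphi_I\|_R^2 .$$
The constant $C$ does not depend on $L$.

*Proof.* Case (W) is immediate. In case (R) put $e_I=\|f\varphi_I\|_R$, so that $\int_If\le Cr_I^{\beta/2}e_I$ by (2). Expand
$$\|f\|_R^2=\sum_{I,J\in\mathcal S}(f1_I,f1_J)_R.$$
Put $d_{IJ}=|x_I-x_J|$. Call a pair *far* if $d_{IJ}\ge40L\max(r_I,r_J)$, and *near* otherwise.

*Near pairs.* Let $I^*=\{|x-x_I|\le41Lr_I\}$. Assigning each near pair to its larger cube bounds their total by $2\sum_{I\in\mathcal S}(f1_I,f1_{I^*})_R$. If $x\in I$ and $\varphi_I(y)<1$, then $|x-y|\ge r_I$. Thus for every $\kappa>0$,
$$(f1_I,f1_{I^*})_R\le e_I^2+Cr_I^{-\beta}\int_If\int_{I^*}f\le C_\kappa e_I^2+\kappa\, r_I^{-\beta}\Big(\int_{I^*}f\Big)^2 .$$
Summing over all dyadic cubes gives $\sum_Ir_I^{-\beta}1_{\{x,y\in I^*\}}\le C_L|x-y|^{-\beta}$. For $\kappa$ small in terms of $L$, the near pairs therefore contribute at most $C_L\sum_{I\in\mathcal S}e_I^2+\frac12\|f\|_R^2$.

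*Far pairs.* Here $(f1_I,f1_J)_R\le C(r_Ir_J)^{\beta/2}d_{IJ}^{-\beta}e_Ie_J$. Since $2e_Ie_J\le e_I^2m_J/m_I+e_J^2m_I/m_J$, their total is at most
$$C\sum_{I\in\mathcal S}\frac{e_I^2}{m_I}\sum_{J\text{ far from }I}m_J(r_Ir_J)^{\beta/2}d_{IJ}^{-\beta}.$$
By (9), $m_J\le\langle u,\varphi_{\hat J}\rangle$. On the support of $\varphi_{\hat J}$ we have $\frac78d_{IJ}\le|x-x_I|\le\frac98d_{IJ}$. By (11), the inner sum is at most
$$C\int u(x)K_I(x)\sum_{J:\,r_J\le|x-x_I|}\Big(\frac{r_J}{|x-x_I|}\Big)^{\beta/2}\varphi_{\hat J}(x)\,dx\le C\langle u,K_I\rangle .$$
Adding the two contributions proves the lemma. ∎

### Step 5. Proof of Proposition 4

Let $\Psi=\sum_IY_IZ_I$, summed over all cubes of generations $1,\dots,n_*$. We have $\mathcal LY_I\ge-C_*r_I^{-2}Y_I$. Since $Y_I',Z_I'\ge0$, we also have $\mathcal L(Y_IZ_I)\ge Y_I\mathcal LZ_I+Z_I\mathcal LY_I$. Hence (8), (9) and Lemma 5 give
$$\mathcal L\Psi\ge c\,\|\sigma(u)\|_R^2\,1_{\{M>8m_0\}}.\tag{12}$$
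By (6) and (10),
$$0\le\Psi\le CB_LS(H)M+CL^{-\beta/2}M^2,\qquad 0\le\Psi'\le CB_LS(H)+CL^{-\beta/2}M.\tag{13}$$

Fix $T<\infty$. Put $\tau=T\wedge\tau_H$, $\eta_t=\eta([0,t]\times\mathbb T)$ and $\mathcal E=E\int_0^\tau\|\sigma(u)\|_R^2dt<\infty$. Applying (5) to $M$ and $M^2$ gives
$$E[M_\tau+\eta_\tau]=M_0,\qquad E\Big[M_\tau^2+2\int_0^\tau M\,d\eta\Big]=M_0^2+\mathcal E .$$
Applying it to $\Psi$, and using (12) and (13), gives
$$E\int_0^\tau\|\sigma(u)\|_R^21_{\{M>8m_0\}}dt\le CB_LS(H)M_0+CL^{-\beta/2}(M_0^2+\mathcal E).$$

For the remaining times, take a smooth convex $k$ on $[0,\infty)$ with $k(0)=0$, $0\le k'\le9m_0$, and $k''=1$ on $[0,8m_0]$. Applying (5) to $k(M)$ gives
$$E\int_0^\tau\|\sigma(u)\|_R^21_{\{M\le8m_0\}}dt\le18m_0M_0\le CS(H)M_0 .$$
Add the last two bounds, choose $L$ so that $CL^{-\beta/2}\le\min(1,\varepsilon)/2$, and let $T\to\infty$. ∎

## 4. Explosion

We need one direction of Kotani's criterion in a form that does not assume the Markov property.

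**Lemma 6.** Let $X\ge0$ be a continuous martingale on $[0,T]$ with deterministic $X_0>0$. Suppose its quadratic variation satisfies $d[X]_t\ge a(X_t)^2dt$ on $\{X_t>0\}$, where $a$ is continuous, positive and nondecreasing on $(0,\infty)$. Then $\int_1^\infty x\,a(x)^{-2}dx=\infty$.

*Proof.* Suppose not, and choose $K>X_0$ with $\varepsilon:=\int_K^\infty x\,a(x)^{-2}dx<T/8$. Let $G$ be the event that $X$ hits $2K$ by time $T/2$.

Write $X$ as a time-changed Brownian motion. With positive probability that Brownian motion hits $2K$ before hitting $X_0/2$ and before time $a(X_0/2)^2T/2$. Hence $P(G)>0$.

Put $\psi(x)=\int_K^\infty(x-y)^+y\,a(y)^{-2}dy$, so that $0\le\psi(x)\le\varepsilon x$. Apply the Itô–Tanaka formula from the hitting time of $2K$. Localization and optional stopping give
$$\frac12E\Big[1_G\int_{T/2}^TX_t1_{\{X_t>K\}}dt\Big]\le2K\varepsilon P(G).$$
For $t\ge T/2$ we have $E[1_GX_t]=2KP(G)$, and $X_t1_{\{X_t>K\}}\ge X_t-K$. So the left side is at least $TKP(G)/4$. This contradicts $\varepsilon<T/8$. ∎

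**Proof of Theorem 1(b).** Let $e$ be the principal eigenfunction of $-\Delta$ on $D$, with eigenvalue $\mu$, normalized so that $0<e\le1$. On the torus, $e=1$ and $\mu=0$.

Suppose that $\tau_\infty>T$ almost surely. Then $X_t=\exp(\mu t)\langle u_t,e\rangle$ is a continuous local martingale on $[0,T]$, with $X_0>0$ and
$$d[X]_t=\exp(2\mu t)\|\sigma(u_t)e\|_R^2\,dt.$$
By Proposition 4 with $H=\infty$, it is a true martingale. By (2) and (3), it satisfies the hypothesis of Lemma 6 with $a(x)=cx\,g(\exp(-\mu T)x/2)$.

However, $(h-1)g(h)^{-1/\theta}\le S(\infty)$ for $h\ge1$, so $g(h)$ grows at least like $h^\theta$. Therefore $\int_1^\infty x\,a(x)^{-2}dx<\infty$, a contradiction. ∎

**Proof of the lower bound in Theorem 2.** Since $S(H)\le CH$, the hypothesis of the theorem, with a large enough constant, implies $H>\max(1,\|u_0\|_\infty)$ and $M_0\le S(H)$.

On the torus $M_{t\wedge\tau_H}$ is a bounded martingale. Let $M_*$ be its limit. On $\{\tau_H=\infty\}$, (2) and (3) give
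$$\int_0^\infty\sigma(M_t/2)^2dt\le C\int_0^\infty\|\sigma(u_t)\|_R^2dt<\infty,$$
so $M_*=0$ there. By Cauchy–Schwarz and Proposition 4 with $\varepsilon=1$,
$$P(\tau_H<\infty)\ge\frac{(EM_*)^2}{EM_*^2}\ge\frac{M_0}{2M_0+CS(H)}\ge\frac{M_0}{(2+C)S(H)} .\qquad∎$$

## 5. Non-explosion

We now prove the upper bound in Theorem 2. Letting $H\to\infty$ in that bound gives Theorem 1(a).

Fix $H,T<\infty$. Redefine $\sigma$ to be $0$ on $(-\infty,0]$ and constant on $[2H,\infty)$. This does not affect $\tau_H$, and makes $\sigma$ bounded, Lipschitz and nondecreasing. We keep the original $g$.

### Step 1. A local moment bound

A *cell* of size $\ell\le1/8$ is a set $\mathcal C=\{|t-t_0|\le\ell^2,\ |x-x_0|\le\ell\}$. Its enlargement is $\mathcal C^*=\{|t-t_0|\le3\ell^2,\ |x-x_0|\le3\ell\}$. We identify $\mathcal C^*$ with a subset of $\mathbb R^{1+d}$, and write $\Gamma_t$ for the heat kernel on $\mathbb R^d$.

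**Lemma 7.** There is $p>2$, depending only on $d$ and $\beta$, with the following property. Let $f$ be predictable and supported in $\mathcal C^*\cap([0,\infty)\times D)$, with $|f|\le1$. Put $U=\ell^{-d-2}\iint f^2$. Then
$$E\sup_{(t,x)\in\mathcal C,\ t\ge0}\Big|\int_0^t\!\!\int\Gamma_{t-s}(x-y)f(s,y)\,W(ds,dy)\Big|^{2p}\le C\ell^{p(2-\beta)}EU^2,$$
$$E\Big|\iint f\,dW\Big|^{2p}\le C\ell^{p(2d+2-\beta)}EU^2 .$$

*Proof.* Take $p$ so large that $\omega=1-\beta/2-(d+2)/p$ satisfies $2p\omega>d+2$. Put $1/a=1/2-1/p$ and $1/b=1/q-1/p$. For deterministic $k$, the Burkholder–Davis–Gundy inequality, (1) and Hölder's inequality give
$$E\Big|\iint kf\,dW\Big|^{2p}\le C\|k\|_{L^a_sL^b_y}^{2p}\,E\Big(\iint|f|^p\Big)^2\le C\|k\|_{L^a_sL^b_y}^{2p}\,\ell^{2(d+2)}EU^2 .$$
Taking $k=1_{\mathcal C^*}$ proves the second bound.

For the first, use
$$\|\partial_t^i\nabla^j\Gamma_t\|_{L^b}\le Ct^{-i-j/2-\beta/4-d/(2p)}\qquad(i+j\le1).$$
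The kernel $k_{t,x}(s,y)=\Gamma_{t-s}(x-y)1_{\{s<t\}}$, restricted to $\mathcal C^*$, therefore has norm at most $C\ell^\omega$. If $\varrho=|t-t'|^{1/2}+|x-x'|$, splitting the time integral at lag $2\varrho^2$ gives $\|k_{t,x}-k_{t',x'}\|_{L^a_sL^b_y}\le C\varrho^\omega$. Kolmogorov's continuity theorem in the parabolic metric, which has dimension $d+2$, completes the proof. ∎

### Step 2. Solutions with absorption above a level

Let $A\ge4$ be a constant depending only on $d$, to be fixed in the proof of Lemma 8. For $1\le h\le H$ define
$$\ell(h)=\frac18\Big(\frac{g(1)}{g(2h)}\Big)^{2/(2-\beta)},\qquad m(h)=h\,\ell(h)^d .$$
Then $\ell(h)\le1/8$, and for a constant $\kappa>0$,
$$\sigma(2h)\,\ell(h)^{1-\beta/2}=\kappa h.\tag{14}$$
Call $h\in[A,H]$ *good* if $h\ge A\|u_0\|_\infty$ and $m(h)\ge m(h/A)/2$. Since $\theta<1$, a good $h$ satisfies
$$\sigma(2h)\le2A^2\sigma(2h/A).\tag{15}$$

For good $h$ and $\Lambda>0$, let $v\ge0$ solve
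$$\partial_tv=\Delta v-\Lambda(v-h)^++\sigma(v)\dot W,\qquad v(0,\cdot)=u_0.\tag{16}$$

Given a bounded predictable $\xi\ge0$ on $[0,T]\times D$, define a probability measure $Q$ by
$$\frac{dQ}{dP}=\exp\Big(-\iint\xi\,dW-\frac12\int_0^T\|\xi\|_R^2dt\Big).\tag{17}$$
By Girsanov's theorem, $\iint f\,d\widetilde W=\iint f\,dW+\int(f,\xi)_R\,dt$ defines a noise $\widetilde W$ whose law under $Q$ is that of $W$ under $P$.

**Lemma 8.** Let $\rho\le T$ be a stopping time such that $v\le2h$ up to time $\rho$. Put
$$m=m(h),\qquad f=\frac{\sigma(v)^2}{\sigma(2h)}1_{\{0\le t\le\rho\}},\qquad J=\int_0^\rho\!\!\int\Lambda(v-h)^+dx\,dt .$$
Then
$$Q\Big(\sup_{t\le\rho,\,x}v\ge h\Big)+\frac1mE_QJ\le\frac{C_2}{m^2}\,E_Q\int\|f\|_R^2\,dt,$$
where $C_2\ge1$ does not depend on $h,H,T,\Lambda,\xi,\rho$ or $u_0$.

*Proof.* Write $\ell=\ell(h)$ and $\bar\sigma=\sigma(2h)$. Since $\xi\ge0$, Lemma 3 gives, for smooth $\psi\ge0$,
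$$\langle v_t,\psi_t\rangle+\int_0^t\langle\Lambda(v-h)^+,\psi\rangle ds\le\langle u_0,\psi_0\rangle+\int_0^t\langle v,(\partial_s+\Delta)\psi\rangle ds+\int_0^t\!\!\int\psi\sigma(v)\,d\widetilde W.\tag{18}$$

Cover $[0,T]\times\mathbb T$ by cells $\mathcal C_i$ of size $\ell$ whose enlargements have bounded overlap. Let $\chi_i$ be a parabolic rescaling of a fixed smooth cutoff with values in $[0,1]$. We take it supported in $\mathcal C_i^*$ and equal to $1$ on $\{|t-t_i|\le2\ell^2,\ |x-x_i|\le2\ell\}$. Put
$$U_i=\ell^{-d-2}\bar\sigma^{-1}\iint_{\mathcal C_i^*}f,$$
and let $G_i$ be the event that $v(t,x)\ge h$ for some $(t,x)\in\mathcal C_i$ with $0\le t\le\rho$.

*The probability of $G_i$.* For $(t,x)\in\mathcal C_i$, use $\psi(s,y)=\Gamma_{t-s+\varepsilon}(x-y)\chi_i(s,y)$ in (18). The function $(\partial_s+\Delta)\psi$ vanishes unless $t-s\ge\ell^2$ or $|x-y|\ge\ell$. It is therefore bounded by $C_0\ell^{-d-2}$, with $C_0\ge1$ depending only on $d$. Letting $\varepsilon\to0$ gives, for $t\le\rho$,
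$$v(t,x)\le\frac h4+C_0\ell^{-d-2}\iint_{\mathcal C_i^*}v\,1_{\{0\le s\le\rho\}}+N_i(t,x).$$
Here $N_i$ is the stochastic convolution of $\chi_i\sigma(v)1_{\{s\le\rho\}}$ with $\Gamma$, driven by $\widetilde W$. By continuity the inequality holds simultaneously for all such $(t,x)$.

By (15), $v\le2h/A+8A^4h\,\sigma(v)^2/\bar\sigma^2$ up to time $\rho$. Fix $A=8\cdot6^{d+1}C_0$. Then
$$v(t,x)\le h/2+ChU_i+N_i(t,x).$$
Markov's inequality, Lemma 7 and (14) now give
$$Q(G_i)\le Q(U_i\ge c)+Q\big(\sup_{\mathcal C_i}|N_i|\ge h/4\big)\le CE_QU_i^2.$$

*The mass absorbed in $\mathcal C_i$.* Let $J_i$ be the contribution of $\mathcal C_i$ to $J$. It vanishes outside $G_i$. Put $N_i'=\int_0^\rho\!\int\chi_i\sigma(v)\,d\widetilde W$. Taking $\psi=\chi_i$ and $t=\rho$ in (18) gives
$$J_i\le(Cm+|N_i'|)1_{G_i}\le(C+1)m1_{G_i}+m^{1-2p}|N_i'|^{2p}.$$
By Lemma 7 and (14), $E_Q|N_i'|^{2p}\le Cm^{2p}E_QU_i^2$. Hence $E_QJ_i\le CmE_QU_i^2$.

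*Summation.* By Cauchy–Schwarz in time, bounded overlap, (2) and (14),
$$\sum_iU_i^2\le\frac{C}{\ell^{2d+2}\bar\sigma^2}\int\!\!\iint_{|x-y|\le6\ell}f(t,x)f(t,y)\,dx\,dy\,dt\le\frac C{m^2}\int\|f\|_R^2\,dt .\qquad∎$$

### Step 3. Levels and weights

Let $h_*$ be the smallest of $1,A,A^2,\dots$ that is at least $\|u_0\|_\infty$. Let $h_1<\dots<h_n$ be the good powers of $A$ in $(h_*,H]$. Put $m_k=m(h_k)$ and $\Sigma=\sum_km_k$.

Let $\Sigma'$ be the sum of $m(h)$ over all powers of $A$ in $(h_*,H]$. Those that are not good satisfy $m(h)<m(h/A)/2$, so $\Sigma'\le2\Sigma+m(h_*)$. Also $\int_{2h}^{2A^2h}g^{-1/\theta}\le Cm(h)$, and these intervals cover $[2Ah_*,H]$. Consequently
$$S(H)\le C(1+\|u_0\|_\infty)+C\Sigma .$$
Under the hypothesis of Theorem 2, with a large enough constant, we obtain $\Sigma\ge cS(H)$.

Put $c_1=1/(32C_2)$ and define
$$\lambda_1=\frac2{c_1\Sigma},\qquad\lambda_{k+1}=\lambda_k+c_1\lambda_k^2m_k .$$
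If $\lambda_km_k<1$, then $\lambda_{k+1}\le2\lambda_k$ and $\lambda_k^{-1}-\lambda_{k+1}^{-1}>c_1m_k/2$. By the choice of $\lambda_1$, this cannot hold for every $k\le n$. Let $N\le n$ be the first index with $\lambda_Nm_N\ge1$.

### Step 4. Layers

Let $v_k$ solve (16) with $h=h_k$ for $1\le k\le N$, and put $v_0\equiv0$. By comparison, $0\le v_1\le\dots\le v_N$. By local uniqueness, $v_N=u$ up to time $\tau_{h_N}$.

Let $\rho$ be the minimum of $T$ and the first time that some $v_k$ reaches $2h_k$. We claim that
$$P(\rho<T)\to0\qquad\text{as }\Lambda\to\infty.\tag{19}$$
Since $-\Lambda(v-h)^+=-\Lambda v+\Lambda(v\wedge h)$, we have $v_k\le h_k+V_k$, where
$$V_k(t)=\int_0^te^{-\Lambda(t-s)}P^D_{t-s}\big(\sigma(v_k)\,dW_s\big).$$
Choose $0<\alpha<(2-\beta)/4$ and $r>(d+2)/(2\alpha)$, with conjugate exponent $r'$. The factorization formula [2, Chapter 5], Hölder's inequality and the boundedness of $\sigma$ give
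$$E\sup_{t\le T,\,x}|V_k|\le C_{T,\sigma,H}\Big(\int_0^Ts^{(\alpha-1-d/(2r))r'}e^{-\Lambda r's}ds\Big)^{1/r'}.$$
The right side tends to zero by dominated convergence. This proves (19).

### Step 5. The change of measure

Define $Q$ by (17) with
$$\xi=1_{\{t\le\rho\}}\sum_{k=1}^N\lambda_k\big(\sigma(v_k)-\sigma(v_{k-1})\big)\ge0,$$
and put $\mathcal E=E_Q\int\|\xi\|_R^2dt<\infty$. Let $f_k,J_k$ be the quantities of Lemma 8 for $v_k$, and let $s_k=\sigma(2h_k)$.

Up to time $\rho$, telescoping gives
$$\sigma(v_k)^2\le2\sum_{i\le k}s_i\big(\sigma(v_i)-\sigma(v_{i-1})\big).$$
For $k<N$ we have $s_{k+1}\ge4s_k$ and $\lambda_{k+1}\le2\lambda_k$. Thus $\sum_{k=i}^N\lambda_ks_i/s_k\le2\lambda_i$, and so $\sum_k\lambda_kf_k\le4\xi$. Since all inner products $(f_j,f_k)_R$ are nonnegative,
$$\sum_{k=1}^N\lambda_k^2\,E_Q\int\|f_k\|_R^2dt\le16\,\mathcal E.\tag{20}$$

The weighted mass $\sum_k\lambda_k\int(v_k-v_{k-1})\,dx$ is nonnegative and starts at $\lambda_1M_0$. Apply Lemma 3 with $\psi=1$ to each $v_k-v_{k-1}$, and sum by parts in $k$. This gives
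$$0\le\lambda_1M_0+\iint\xi\,dW+\sum_{k<N}(\lambda_{k+1}-\lambda_k)J_k .$$
We have $E_Q\iint\xi\,dW=-\mathcal E$. By Lemma 8 and (20),
$$\mathcal E\le\lambda_1M_0+c_1\sum_{k<N}\lambda_k^2m_kE_QJ_k\le\lambda_1M_0+16c_1C_2\,\mathcal E .$$
Hence $\mathcal E\le2\lambda_1M_0$.

Let $G=\{\sup_{t\le\rho,\,x}v_N\ge h_N\}$. Lemma 8, (20) and $\lambda_Nm_N\ge1$ give $Q(G)\le16C_2\mathcal E$.

To return to $P$, put $\mathcal D=dP/dQ$, so that $E_Q\log\mathcal D=-\mathcal E/2$. The inequality $\sqrt{\mathcal D}\ge1+\frac12\log\mathcal D$ yields $E_Q(\sqrt{\mathcal D}-1)^2\le\mathcal E/2$. Since $\mathcal D\le2+2(\sqrt{\mathcal D}-1)^2$,
$$P(G)\le2Q(G)+\mathcal E\le C\lambda_1M_0\le\frac{CM_0}{S(H)} .$$

Finally, $\{\tau_H\le T\}\subset G\cup\{\rho<T\}$. Let $\Lambda\to\infty$, using (19), and then let $T\to\infty$. We obtain $P(\tau_H<\infty)\le CM_0/S(H)$. This completes the proofs of Theorems 1 and 2. ∎
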